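# Von Neumann Entropy Penalization and Optimal Estimation of Gibbs States at Every Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** An unknown state $\rho$ of $N$ qubits is to be estimated from single-qubit Pauli measurements of $n$ copies. If $\rho$ is the Gibbs state of a Hamiltonian with $p$ local terms on a known graph of bounded degree, it is shown that least squares with the von Neumann entropy penalty has Kullback-Leibler error of order $p/n$ at every positive temperature. No joint measurement of the copies gives a better rate. For an arbitrary $\rho$, an entropy penalized estimator that uses no interaction graph satisfies the sharp oracle inequality
$$
K(\rho\|\hat\rho)\le \inf_{\lambda}\Bigl[K(\rho\|\rho_\lambda)+C\,\frac{\|\lambda\|_0\log N}{n}\Bigr],
$$
where $\rho_\lambda$ runs over the Gibbs states of all $k$-body Hamiltonians of bounded local strength, with no restriction on range or degree. Both results rest on curvature bounds for the quantum log-partition function. In particular, on every graph of bounded degree and at every inverse temperature $\beta\ge1$, this function is strongly convex with constant $e^{-O(\beta)}$, independent of $N$.

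## 1. Introduction

Let $m=2^N$ and let $\mathcal S$ be the set of $m\times m$ density matrices. Denote by $\sigma_1,\sigma_2,\sigma_3$ the Pauli matrices and let $\sigma_0=I_2$. To $a\in\{0,1,2,3\}^N$ there corresponds the *Pauli word* $E_a:=\sigma_{a_1}\otimes\dots\otimes\sigma_{a_N}$, with support $X_a:=\{i:a_i\ne0\}$ and weight $|a|:=|X_a|$. Fix $k\ge1$ and let $\mathcal P:=\{a:1\le|a|\le k\}$, so that $|\mathcal P|\le(3N)^k$. For $\lambda\in\mathbb R^{\mathcal P}$, define
$$
H_\lambda:=\sum_a\lambda_aE_a,\qquad F(\lambda):=\log{\rm tr}\,e^{-H_\lambda},\qquad \rho_\lambda:=e^{-H_\lambda-F(\lambda)} .
$$
The inverse temperature is absorbed in $\lambda$. It enters through the class
$$
\Theta(\beta):=\Bigl\{\lambda\in\mathbb R^{\mathcal P}:\ \max_{i\le N}\sum_{a:\,i\in X_a}|\lambda_a|\le\beta\Bigr\},\qquad\beta\ge1 .
$$
Since $\beta$ is arbitrary, the states $\rho_\lambda$ may be critical or have long range order.

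**Example 1. Bounded degree.** A set $\mathcal A\subset\mathcal P$ has *degree at most* $\Delta$ if each qubit lies in at most $\Delta$ of the supports $X_a$, $a\in\mathcal A$. This covers all finite range lattice models, as well as models on expanders. We regard $\mathbb R^{\mathcal A}$ as a subspace of $\mathbb R^{\mathcal P}$.

**Example 2. Long range interactions.** The classes $\Theta(\beta)$ also contain mean field models, and pair interactions on $\mathbb Z^D$ that decay as ${\rm dist}^{-\alpha}$ with $\alpha>D$.

The data come from $n$ copies of a state $\rho\in\mathcal S$. Each qubit of each copy is measured in an independent, uniformly random Pauli basis, as in Huang, Kueng and Preskill (2020). If the bases used on copy $j$ agree with $a$ on $X_a$, let $Y_{ja}$ be $3^{|a|}$ times the product of the outcomes on $X_a$. Otherwise let $Y_{ja}=0$. Then $\mathbb EY_{ja}={\rm tr}(\rho E_a)$ and $|Y_{ja}|\le3^k$.

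Koltchinskii (2011) proposed to estimate density matrices by least squares with the von Neumann entropy penalty. For the design $\{E_a:a\in\mathcal A\}$, his estimator is
$$
\hat\rho^{\varepsilon}:={\rm argmin}_{S\in\mathcal S}\Bigl[\frac1n\sum_{j=1}^n\sum_{a\in\mathcal A}\bigl(Y_{ja}-{\rm tr}(SE_a)\bigr)^2+\varepsilon\,{\rm tr}(S\log S)\Bigr].\tag{1.1}
$$
He proved oracle inequalities for low rank oracles and for Gibbs oracles. Koltchinskii and Xia (2015) showed that the low rank rates are optimal up to logarithms. In both cases, however, the required sample size is polynomial in $m=2^N$. This is unavoidable for low rank states. A local Gibbs state, on the other hand, has only about $N$ parameters, and one would like to know whether entropy maximization estimates it at the parametric rate.

This is a question about the curvature of $F$. Without curvature, the usual argument gives a Kullback-Leibler error of order $N/\sqrt n$ in Example 1. Anshu, Arunachalam, Kuwahara and Soleimanifar (2021) proved that on a lattice $F$ is strongly convex with constant $e^{-{\rm poly}(\beta)}/N$, and deduced that the maximum entropy method recovers $\lambda$ in the Euclidean norm from about $N^3$ copies. Haah, Kothari and Tang (2024) removed the factor $1/N$ at high temperature, where cluster expansions converge. As far as we know, it has remained open whether this factor can be removed at low temperature.

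Later work has mostly turned to other estimators of the coefficients $\lambda_a$. Bakshi, Liu, Moitra and Tang (2024) gave a polynomial time algorithm at every temperature. On lattices, Chen, Anshu and Nguyen (2025) obtained nearly optimal bounds in the sup-norm, and Yang (2026) reduced the temperature dependence to $e^{O(\beta)}$. These two methods measure regions that grow with $\beta$ and with the accuracy. Unknown interaction graphs were treated by Lewis, Tang and Wright (2026) at high temperature and by Bergamaschi (2026) on lattices.

Such results do not give optimal rates for the state itself. In a ferromagnet below the critical temperature, an error of order $1/N$ in the field at each site already changes the state by a constant in nuclear norm. Bluhm et al (2026) estimate the state directly, from a number of copies polynomial in $N$ and $\beta$.

We prove strong convexity with a constant independent of $N$ and with the optimal exponential order in $\beta$. We also prove a restricted form of it that holds without any bound on the degree. These bounds give the minimax rates for estimation of Gibbs states, and show that entropy penalization attains them with single-qubit measurements.

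## 2. An Overview of Main Results

Let $K(S_1\|S_2):={\rm tr}\,S_1(\log S_1-\log S_2)$ and $K(S_1;S_2):=K(S_1\|S_2)+K(S_2\|S_1)$. The Hellinger (Bures) metric is defined by $d_H^2(S_1,S_2):=2-2\,{\rm tr}(S_1^{1/2}S_2S_1^{1/2})^{1/2}$. It satisfies
$$
\tfrac14\|S_1-S_2\|_1^2\le d_H^2(S_1,S_2)\le K(S_1\|S_2).\tag{2.1}
$$
Here $\|\cdot\|_1$ is the nuclear norm. We write $\|\cdot\|$ for the operator norm and $|\cdot|$ for the Euclidean norm. Denote $e(S):=({\rm tr}\,SE_a)_{a\in\mathcal A}$ and $\bar Y:=(n^{-1}\sum_jY_{ja})_{a\in\mathcal A}$.

For a convex function $\psi$ on $\mathbb R^{\mathcal A}$ with Legendre transform $\psi^*$, consider
$$
\hat\rho_\psi:={\rm argmin}_{S\in\mathcal S}\bigl[\psi^*(e(S)-\bar Y)+{\rm tr}(S\log S)\bigr].\tag{2.2}
$$
The choice $\psi(\mu)=\varepsilon|\mu|^2/4$ gives (1.1). Other choices change the loss and keep the entropy penalty. In all the cases below, $\hat\rho_\psi=\rho_{\hat\lambda}$ for some $\hat\lambda\in\mathbb R^{\mathcal A}$ (Lemma 4).

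**Theorem 1.** *Let $\mathcal A$ have degree at most $\Delta$ and cardinality $p$. There is a constant $C=C(k,\Delta)$ such that the following holds for all $\beta\ge1$ and $t>0$, with*
$$
\delta_n:=e^{C\beta}\,\frac{p(1+t)}{n}.
$$

*(a) Suppose $\rho=\rho_\lambda$ with $\lambda\in\Theta(\beta)\cap\mathbb R^{\mathcal A}$. If $\delta_n\le1$ and $0<\varepsilon\le n^{-1/2}$, then with probability at least $1-e^{-t}$ the estimator (1.1) satisfies*
$$
K(\hat\rho^\varepsilon;\rho)+|\hat\lambda-\lambda|^2\le\delta_n .
$$

*(b) Let $\psi=0$ on $\Theta(\beta)\cap\mathbb R^{\mathcal A}$ and $\psi=+\infty$ elsewhere. For every $\rho\in\mathcal S$ and every $n$, with probability at least $1-e^{-t}$,*
$$
K(\rho\|\hat\rho_\psi)\le\inf_{\lambda\in\Theta(\beta)\cap\mathbb R^{\mathcal A}}K(\rho\|\rho_\lambda)+\delta_n .
$$

By (2.1), at any fixed temperature $O(N/\delta^2)$ copies suffice to estimate the whole state to accuracy $\delta$ in nuclear norm. The estimator in (a) does not use the value of $\beta$.

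The next theorem requires neither a known graph nor a bound on the degree. Define
$$
\gamma:=2^{k+3},\qquad w_a:=\gamma^{|a|},\qquad\|v\|_w:=\sum_aw_a|v_a| .
$$

**Theorem 2.** *Let $\mathcal A=\mathcal P$ and $\varepsilon\ge3^k\sqrt{2(t+\log(2|\mathcal P|))/n}$. Let $\psi(\mu)=\varepsilon\|\mu\|_w$ on $\Theta(\beta)$ and $\psi=+\infty$ elsewhere. There is a constant $C=C(k)$ such that, for every $\rho\in\mathcal S$, with probability at least $1-e^{-t}$,*
$$
K(\rho\|\hat\rho_\psi)\le\inf_{\lambda\in\Theta(\beta)}\Bigl[K(\rho\|\rho_\lambda)+(2\beta)^{C\beta}\sum_{a\in\mathcal P}\bigl(\varepsilon^2\wedge\varepsilon|\lambda_a|\bigr)\Bigr].\tag{2.3}
$$

Take the smallest admissible $\varepsilon$. An oracle with $s$ nonzero coefficients then costs a multiple of $s(t+\log N)/n$, wherever these coefficients are located. For the power law interactions of Example 2, the sum in (2.3) is $O(N\varepsilon^{2-D/\alpha})$. The resulting rate $N(\log N/n)^{1-D/(2\alpha)}$ is attained without knowledge of $\alpha$ or of the positions of the qubits.

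The rates $p/n$ and $s\log N/n$ are optimal even for joint measurements of all the copies. For our design, the exponential dependence on $\beta$ is also necessary.

**Theorem 3.** *In each of the following cases, for every estimator $\hat\rho\in\mathcal S$ there is a state $\rho_\lambda$ in the class for which the stated inequality holds with probability at least $1/3$. In (a) and (b) the measurement of $\rho_\lambda^{\otimes n}$ is arbitrary. The constant $c>0$ depends only on $k,\Delta$ in (a) and is numerical otherwise.*

*(a) For the class $\Theta(1)\cap\mathbb R^{\mathcal A}$, with any $\mathcal A$ as in Theorem 1: $\ \|\hat\rho-\rho_\lambda\|_1^2\ge c\,(p/n\wedge1)$.*

*(b) For the class of $\lambda\in\Theta(1)$ with at most $s$ nonzero coefficients, where $k\ge2$, $N\ge128$ and $1\le s\le N/2$: $\ \|\hat\rho-\rho_\lambda\|_1^2\ge c\,(s\log N/n\wedge1)$.*

*(c) For the class of $\lambda\in\Theta(\beta)$ supported on words of weight one, with the measurements of Section 1 and $n\ge Ne^{3\beta}$: $\ d_H^2(\hat\rho,\rho_\lambda)\ge c\,e^{\beta}N/n$.*

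The upper bounds follow from the next result, which is the core of the paper. Denote by $\mathcal I_\mu(v):=v^\top\nabla^2F(\mu)v$ the Hessian form, and by $v_J$ the restriction of $v$ to $J$.

**Theorem 4.** *Let $\beta\ge1$ and $\mu\in\Theta(\beta)$.*

*(a) If $\mathcal A$ has degree at most $\Delta$, then, with $C=C(k,\Delta)$,*
$$
\mathcal I_\mu(v)\ge e^{-C\beta}|v|^2\qquad\text{for all }v\in\mathbb R^{\mathcal A}.
$$

*(b) For all $v\in\mathbb R^{\mathcal P}$ and all $J\subset\mathcal P$, with $C=C(k)$,*
$$
\|v_J\|_w\le\tfrac14\|v\|_w+(2\beta)^{C\beta}\sqrt{|J|\,\mathcal I_\mu(v)} .
$$

Part (a) is sharp up to the value of $C$, since for one qubit in a field of size $\beta$ the curvature is $\cosh^{-2}\beta$. It implies that
$$
|\lambda-\mu|\le e^{C\beta}|e(\rho_\lambda)-e(\rho_\mu)|,\qquad \lambda,\mu\in\Theta(\beta)\cap\mathbb R^{\mathcal A}.
$$
Thus a local Hamiltonian is a Lipschitz function of the thermal expectations of its own terms, uniformly in $N$. Part (b) is a compatibility condition of the kind that is usually assumed in the theory of $\ell_1$-penalization (van de Geer (2008)). Here it holds on all of $\Theta(\beta)$.

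The proof of Theorem 4 is of Cramér-Rao type. We construct linear functionals $\ell_a$ such that $\ell_a(H_v)$ approximately recovers $v_a$. Each $\ell_a$ is built from commutators with operators concentrated near $X_a$, and is represented by an operator concentrated there too. Distant functionals are therefore almost orthogonal, whether or not correlations decay in $\rho_\mu$. Bessel's inequality then bounds $\sum_a|\ell_a(H_v)|^2$ by $\mathcal I_\mu(v)$ with no loss in $N$.

The results are statistical. Solving (2.2) involves the partition function, and we make no claim about running time. We also do not know whether $(2\beta)^{C\beta}$ can be replaced by $e^{C\beta}$ when the degree is unbounded.

Section 3 collects the tools. Theorem 4 is proved in Section 4, Theorems 1 and 2 in Section 5, and Theorem 3 in Section 6.

## 3. Preliminaries: Inner Products, Locality and Smoothing

Throughout Sections 3 and 4, $\mu\in\Theta(\beta)$ is fixed, $H:=H_\mu$ and $\rho:=\rho_\mu$.

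### 3.1. Inner products and the Hessian

For $s\in[0,1]$, define inner products on $m\times m$ matrices by
$$
\langle W,O\rangle_s:={\rm tr}(\rho^sW^*\rho^{1-s}O),\qquad\langle W,O\rangle_B:=\int_0^1\langle W,O\rangle_s\,ds .
$$
Let $V:=H_v-{\rm tr}(\rho H_v)I$. Duhamel's formula gives $\partial F(\mu)/\partial\mu_a=-{\rm tr}(\rho E_a)$ and
$$
\mathcal I_\mu(v)=\langle V,V\rangle_B=\sum_{i,j}|V_{ij}|^2L(p_i,p_j).
$$
Here $p_i$ are the eigenvalues of $\rho$, the entries $V_{ij}$ are taken in its eigenbasis, and $L(x,y)=(x-y)/(\log x-\log y)$ is the logarithmic mean. Since $\sqrt{xy}\le L(x,y)$,
$$
\langle V,V\rangle_{1/2}\le\mathcal I_\mu(v).\tag{3.1}
$$
Also $(x+y)/2\le L(x,y)(1+|\log x-\log y|)$, so the Cauchy-Schwarz inequality gives
$$
\langle V,V\rangle_1\le\mathcal I_\mu(v)+\mathcal I_\mu(v)^{1/2}\,\langle[H,V],[H,V]\rangle_B^{1/2}.\tag{3.2}
$$
Finally, integrating $\frac d{ds}\rho^sG\rho^{1-s}=-\rho^s[H,G]\rho^{1-s}$ shows that, for all $G$ and $O$,
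$$
{\rm tr}(\rho[G,O])=\langle[H,G^*],O\rangle_B .\tag{3.3}
$$
Relations (3.2) and (3.3) are classical. They belong to the circle of the Falk-Bruch and Bogoliubov inequalities (see Dyson, Lieb and Simon (1978)).

### 3.2. Norms that measure locality

For $x=(i,\alpha)\in\{1,\dots,N\}\times\{1,2,3\}$, let $\sigma_x$ be $\sigma_\alpha$ acting on qubit $i$, and let $\partial_xO:=\frac12[\sigma_x,O]$. We write $x\in X$ if $i\in X$. For an integer $q\ge0$, define
$$
\|O\|_{(q)}:=\sum_{r=0}^q\frac1{r!}\sum_{x_1,\dots,x_r}\|\partial_{x_1}\cdots\partial_{x_r}O\| .
$$
The term with $r=1$ is the oscillation seminorm familiar from the theory of spin systems (see, e.g., Majewski and Zegarlinski (1995)). The norms are invariant under taking adjoints and, by the Leibniz rule, submultiplicative. If $O$ is supported in $X$, then $\|O\|_{(q)}\le e^{3|X|}\|O\|$. For $q\ge1$,
$$
\|O\|_{(q)}-\|O\|\le\sum_x\|\partial_xO\|_{(q-1)}\le q\|O\|_{(q)} .\tag{3.4}
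$$
If $E$ is a Pauli word supported in $X$, then commuting $O$ through one factor of $E$ at a time gives
$$
\|[E,O]\|\le2\sum_{x\in X}\|\partial_xO\|,\qquad\|[E,O]\|_{(q)}\le2e^{3|X|}\sum_{x\in X}\|\partial_xO\|_{(q)} .\tag{3.5}
$$

**Lemma 1.** *Let $\langle\cdot,\cdot\rangle$ be any inner product on matrices and let $\ell_a=\langle W_a,\cdot\rangle$ be a finite family of functionals. Suppose that $\|W_a\|_{(q)}\le B_1$ for all $a$, and that $\sum_a|\ell_a(O)|\le B_2\|O\|_{(q)}$ for all $O$. Then, for every $O$ and every $W=\sum_au_aW_a$,*
$$
\sum_a|\ell_a(O)|^2\le B_1B_2\langle O,O\rangle,\qquad\langle W,W\rangle\le B_1B_2|u|^2 .
$$

**Proof.** The Gram matrix $(\ell_a(W_b))_{a,b}$ is Hermitian, and its absolute column sums are at most $B_1B_2$. Hence its operator norm is at most $B_1B_2$, which is equivalent to each of the two bounds. ∎

Let $H_0:=H/\beta$, $\ \mathcal LO:=i[H_0,O]$ and $\tau_t:=e^{t\mathcal L}$. For a Pauli word $E$ supported in $X$, the definition of $\Theta(\beta)$ implies
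$$
\|\tau_tE-E\|\le2|X||t|,\qquad\|\mathcal LE\|_{(q)}\le2|X|e^{3(|X|+k)} .\tag{3.6}
$$
The next lemma is a version of the bound of Lieb and Robinson (1972) for multiple commutators.

**Lemma 2.** *There is a constant $c=c(k)\ge1$ such that, for $1\le q\le k$, all $t\in\mathbb R$ and all $O$,*
$$
\|\tau_tO\|_{(q)}\le ce^{c|t|}\|O\|_{(q)},\qquad\sum_x\|(\tau_t\partial_x\tau_{-t}-\partial_x)O\|_{(q-1)}\le c|t|e^{c|t|}\|O\|_{(q)} .
$$

**Proof.** By symmetry, assume $t\ge0$. Let $\mathcal B_x:=\partial_x\mathcal L-\mathcal L\partial_x$, so that $\mathcal B_xO=i[\partial_xH_0,O]$. For each $a\in\mathcal P$, at most $2k$ of the matrices $\partial_xE_a$ are nonzero. Up to a phase, each of them is a Pauli word supported in $X_a$. By (3.5) and the definition of $\Theta(\beta)$,
$$
\sum_x\|\mathcal B_xO\|_{(q-1)}\le4ke^{3k}\sum_a\frac{|\mu_a|}{\beta}\sum_{y\in X_a}\|\partial_yO\|_{(q-1)}\le4ke^{3k}\sum_y\|\partial_yO\|_{(q-1)} .\tag{3.7}
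$$
Differentiating $s\mapsto\tau_{t-s}\partial_x\tau_s$ gives
$$
\partial_x\tau_t=\tau_t\partial_x+\int_0^t\tau_{t-s}\mathcal B_x\tau_s\,ds .\tag{3.8}
$$

We prove the first bound by induction on $q$. It is trivial for $q=0$. Suppose it holds for $q-1$ with a constant $c'$, and let $u(t):=\sum_x\|\partial_x\tau_tO\|_{(q-1)}$. By (3.7) and (3.8),
$$
u(t)\le c'e^{c't}u(0)+4ke^{3k}c'\int_0^te^{c'(t-s)}u(s)\,ds .
$$
Gronwall's inequality and (3.4) give the first bound for $q$.

Next, (3.8) yields
$$
\tau_t\partial_x\tau_{-t}-\partial_x=-\int_0^t\tau_{t-s}\mathcal B_x\tau_{s-t}\,ds .
$$
The second bound now follows from the first one, (3.7) and (3.4), after increasing $c$. ∎

### 3.3. Smoothing in time

For a local operator $A$, the norm of $\rho A\rho^{-1}$ need not be bounded uniformly in $N$. The standard remedy is to average $A$ over the dynamics (Bratteli and Robinson (1987), Section 2.5.3). Such averages were used for Hamiltonian learning by Anshu et al (2021) and by Chen, Anshu and Nguyen (2025).

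Let $f$ be a probability density on $\mathbb R$ that extends to an entire function with Gaussian decay in every horizontal strip. With $c$ from Lemma 2, define
$$
\tilde A:=\int f(t)\,\tau_tA\,dt,\qquad\Gamma(f):=\sup_{|y|\le\beta}\int|f(t+iy)|\,ce^{c|t|}\,dt .
$$
Clearly $\|\tilde A\|\le\|A\|$. For $|s|\le1$, shifting the contour gives
$$
\rho^s\tilde A\rho^{-s}=\int f(t-is\beta)\,\tau_tA\,dt,\qquad\text{so that}\qquad\|\rho^s\tilde A\rho^{-s}\|_{(q)}\le\Gamma(f)\|A\|_{(q)},\quad q\le k.\tag{3.9}
$$

**Lemma 3.** *For each $\eta\in(0,1]$, there are such densities $f_1,f_2$ and a constant $C=C(k,\eta)$ with*
$$
\int|t|f_1(t)\,dt\le\eta,\quad\Gamma(f_1)\le e^{C\beta};\qquad\int|t|e^{c|t|}f_2(t)\,dt\le\eta,\quad\Gamma(f_2)\le(2\beta)^{C\beta}.
$$

**Proof.** We multiply a Gaussian by a product of the type used by Ingham (1934). For $r\ge1$ and $\Omega\ge4c$, let
$$
g_r(z):=e^{-z^2/\beta}\prod_{j=1}^r\Bigl(\frac{\sin(z/j)}{z/j}\Bigr)^2,\qquad f(t):=\frac{\Omega\, g_r(\Omega t)}{\int g_r}.
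$$
On $[-1,1]$ we have $g_r\ge e^{-1}\prod_{j\ge1}(1-1/(6j^2))^2$. Hence $\int g_r\ge1/C_0$ for a numerical constant $C_0$. Since $|\sin z/z|\le e^{|{\rm Im}\,z|}$,
$$
\Gamma(f)\le C_0c\,\exp\bigl\{\Omega^2\beta+2\Omega\beta(1+\log r)\bigr\}\int e^{-x^2/\beta+|x|/4}\,dx .\tag{3.10}
$$
The last integral is at most $2\sqrt{\pi\beta}\,e^{\beta/64}$.

For $f_1$, take $r=2$. Then $g_2(x)\le1\wedge4x^{-4}$, and so $\int|t|f_1\le5C_0/\Omega$.

For $f_2$, take $r=\lceil\beta\rceil$. If $|x|\le er$, each of the first $\lfloor|x|/e\rfloor$ factors of the product is at most $e^{-2}$. If $|x|>er$, the Gaussian factor is at most $e^{-|x|}$. In both cases $g_r(x)\le e^{2-|x|/2}$, and so
$$
\int|t|e^{c|t|}f_2(t)\,dt\le\frac{C_0e^2}{\Omega}\int|x|e^{-|x|/4}\,dx .
$$

It remains to choose $\Omega$ large, depending only on $k$ and $\eta$, and to apply (3.10). ∎

## 4. Curvature of the Log-Partition Function

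We start with part (b), in which every operator is smoothed. Part (a) leaves one commutator unsmoothed. This allows the use of $f_1$, but requires an additional argument.

**Proof of Theorem 4(b).** In this proof, $C_1,C_2,\dots$ depend only on $k$.

**Step 1. Functionals that recover the coefficients.** Let $a\in\mathcal P$ have support $\{i_1<\dots<i_r\}$. Put $x_j:=(i_j,\alpha_j)$, where $\alpha_j$ is the cyclic successor of $a_{i_j}$ in $\{1,2,3\}$. Each $\sigma_{x_j}$ anticommutes with $E_a$, and the map $a\mapsto(x_1,\dots,x_r)$ is injective. Let
$$
Q_a:=\sigma_{x_1}\cdots\sigma_{x_r},\qquad D_a:=\partial_{x_1}\cdots\partial_{x_r}.
$$
Then $D_aE_b=Q_aE_b$ if $E_b$ anticommutes with all the $\sigma_{x_j}$, and $D_aE_b=0$ otherwise.

Let $P$ be uniformly distributed on the $4^r$ Pauli words supported in $X_a$, and let $B:=PE_aQ_a$. Up to a phase, $B$ is a Pauli word supported in $X_a$. Define
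$$
\ell_a^0(O):=\mathbb E_P\,{\rm tr}\bigl(\rho\,B\,(D_aO)\,P\bigr).
$$
Write $a\preceq b$ if $b$ agrees with $a$ on $X_a$. The average $\mathbb E_P\,PE_aE_bP$ equals $E_aE_b$ if $a\preceq b$, and vanishes otherwise. Therefore
$$
\ell_a^0(E_b)={\rm tr}(\rho E_aE_b)\,\mathbf 1\{a\preceq b\}.
$$
There are fewer than $2^k$ words $a\preceq b$ with $a\ne b$, and all of them have smaller weight than $b$. Hence
$$
\sum_aw_a|\ell_a^0(E_b)-\delta_{ab}|\le2^kw_b/\gamma=w_b/8 .\tag{4.1}
$$

**Step 2. Smoothing.** Use the density $f_2$ of Lemma 3, with $\eta$ to be chosen. Let $\tilde\partial_xO:=\frac12[\tilde\sigma_x,O]$ and $\tilde D_a:=\tilde\partial_{x_1}\cdots\tilde\partial_{x_r}$, and define
$$
\ell_a(O):=\mathbb E_P\,{\rm tr}\bigl(\rho\,\tilde B\,(\tilde D_aO)\,\tilde P\bigr).
$$
Since $\tilde\partial_x=\int f_2(t)\,\tau_t\partial_x\tau_{-t}\,dt$, Lemma 2 and (3.4) give, for $1\le q\le k$,
$$
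\sum_x\|(\tilde\partial_x-\partial_x)O\|_{(q-1)}\le c\eta\|O\|_{(q)},\qquad\sum_x\|\tilde\partial_xO\|_{(q-1)}\le(k+c)\|O\|_{(q)} .
$$
Replace the factors of $D_a$ one at a time, and sum successively over $x_1,\dots,x_r$. This yields
$$
\sum_a\|(\tilde D_a-D_a)O\|\le C_1\eta\|O\|_{(k)},\qquad\sum_a\bigl(\|D_aO\|+\|\tilde D_aO\|\bigr)\le C_1\|O\|_{(k)} .
$$
By (3.6), both $\|\tilde B-B\|$ and $\|\tilde P-P\|$ are at most $2k\eta$. Consequently,
$$
\sum_a|\ell_a(O)|\le C_1\|O\|_{(k)},\qquad\sum_a|\ell_a(O)-\ell_a^0(O)|\le C_2\eta\|O\|_{(k)} .\tag{4.2}
$$

Choose $\eta$ so that $\gamma^kC_2e^{3k}\eta\le1/8$. Then (4.1) and (4.2) imply $\sum_aw_a|\ell_a(E_b)-\delta_{ab}|\le w_b/4$ for all $b\in\mathcal P$. By linearity, $\sum_aw_a|\ell_a(H_v)-v_a|\le\|v\|_w/4$, and therefore
$$
\|v_J\|_w\le\tfrac14\|v\|_w+\gamma^k|J|^{1/2}\Bigl(\sum_a|\ell_a(H_v)|^2\Bigr)^{1/2}.\tag{4.3}
$$

**Step 3. Bessel's inequality.** Expanding the commutators shows that $\ell_a(O)$ is an average of terms $\pm{\rm tr}(\rho U_1OU_2)$. Here $U_1$ and $U_2$ are products with at most $k+2$ factors in total. Up to a phase, each factor is a smoothed Pauli word of weight at most $k$. We have
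$$
{\rm tr}(\rho U_1OU_2)=\langle W,O\rangle_{1/2},\qquad W^*:=(\rho^{-1/2}U_2\rho^{1/2})(\rho^{1/2}U_1\rho^{-1/2}).
$$
By (3.9) and submultiplicativity, $\ell_a=\langle W_a,\cdot\rangle_{1/2}$ with $\|W_a\|_{(k)}\le(e^{3k}\Gamma(f_2))^{k+2}$. Since $\ell_a(I)=0$, we have $\ell_a(H_v)=\ell_a(V)$. Lemma 1, the first bound in (4.2) and (3.1) now give
$$
\sum_a|\ell_a(H_v)|^2\le C_3\Gamma(f_2)^{k+2}\,\mathcal I_\mu(v).
$$
Substituting this in (4.3) and using Lemma 3 completes the proof. ∎

**Proof of Theorem 4(a).** Use the density $f_1$ with $\eta:=1/(8k^2\Delta^2)$. In this proof, $\Lambda\ge1$ denotes a quantity of the form $e^{C(k,\Delta)\beta}$, whose value may change from line to line.

**Step 1. Functionals that recover the coefficients.** For $a\in\mathcal A$, choose $x_a=(i_a,\alpha_a)$ such that $A_a:=\sigma_{x_a}$ anticommutes with $E_a$. Let $R_a$ be the union of the supports $X_b$, $b\in\mathcal A$, that contain $i_a$. Then $|R_a|\le k\Delta$, and each qubit lies in at most $k\Delta^2$ of the sets $R_a$.

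Let $P$ be uniformly distributed on the Pauli words supported in $R_a$, let $B:=PE_aA_a$, and define
$$
\ell_a(O):=\mathbb E_P\,{\rm tr}\bigl(\rho\,\tilde B\,(\partial_{x_a}O)\,\tilde P\bigr).
$$
Each $x$ equals $x_a$ for at most $\Delta$ words $a$, so
$$
\sum_{a\in\mathcal A}|\ell_a(O)|\le\Delta\|O\|_{(1)} .\tag{4.4}
$$

Let $b\in\mathcal A$. If $E_b$ commutes with $A_a$, then $b\ne a$ and $\ell_a(E_b)=0$. Otherwise $i_a\in X_b\subset R_a$, and
$$
\mathbb E_P\,B(\partial_{x_a}E_b)P=\mathbb E_P\,PE_aE_bP=\delta_{ab}I .
$$
Together with (3.6), this shows that in both cases
$$
|\ell_a(E_b)-\delta_{ab}|\le4k\Delta\eta\,\mathbf 1\{i_a\in X_b\}.
$$
The matrix of indicators has at most $\Delta$ nonzero entries in each row and at most $k\Delta$ in each column. Hence $(\ell_a(E_b))_{a,b\in\mathcal A}$ differs from the identity by at most $4k^{3/2}\Delta^2\eta\le1/2$ in operator norm. It follows that
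$$
|v|^2\le4\sum_{a\in\mathcal A}|\ell_a(V)|^2,\qquad v\in\mathbb R^{\mathcal A}.\tag{4.5}
$$

**Step 2. Splitting the functionals.** Define
$$
G_a:=\tfrac12\mathbb E_P\,A_a\tilde P\,(\rho\tilde B\rho^{-1}),\qquad G_a':=\tfrac12\mathbb E_P\,(\rho^{-1}\tilde P\rho)\,\tilde BA_a .
$$
The unsmoothed factor $A_a$ is never conjugated by $\rho$. By cyclicity of the trace,
$$
\ell_a(O)={\rm tr}(\rho G_a'O)-{\rm tr}(\rho OG_a)=\phi_a(O)+\chi_a(O),
$$
where, in view of (3.3),
$$
\phi_a(O):={\rm tr}(\rho[G_a,O])=\langle[H,G_a^*],O\rangle_B,\qquad\chi_a(O):=\langle(G_a'-G_a)^*,O\rangle_1 .
$$

We verify the hypotheses of Lemma 1, with $q=1$, for both families. By (3.9), $\|G_a\|_{(1)}$ and $\|G_a'\|_{(1)}$ are at most $\Lambda$. The derivation $[H,\cdot]=-i\beta\mathcal L$ commutes with smoothing and with conjugation by $\rho$. Hence (3.6) and (3.9) also give $\|[H,G_a^*]\|_{(1)}\le\Lambda$.

Next, let $M_a(t)$ be the maximum of $\|[\tau_tE,O]\|$ over the Pauli words $E$ supported in $R_a$. By (3.5) and Lemma 2,
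$$
\sum_aM_a(t)\le2\sum_a\sum_{x\in R_a}\|\partial_x\tau_{-t}O\|\le2k\Delta^2\,ce^{c|t|}\|O\|_{(1)} .
$$
The Leibniz rule, applied to the three factors of $G_a$, and (3.9) give
$$
\|[G_a,O]\|\le\Gamma(f_1)\Bigl[M_a(0)+\int\bigl(f_1(t)+|f_1(t-i\beta)|\bigr)M_a(t)\,dt\Bigr].
$$
Summing over $a$ yields $\sum_a|\phi_a(O)|\le\Lambda\|O\|_{(1)}$. By (4.4), the same bound holds for $\chi_a=\ell_a-\phi_a$. Lemma 1 and (4.5) now imply
$$
|v|^2\le\Lambda\bigl(\mathcal I_\mu(v)+\langle V,V\rangle_1\bigr).\tag{4.6}
$$

**Step 3. From the variance to the Hessian.** Apply Lemma 1 once more, to $W_b:=[H,E_b]$, $b\in\mathcal A$, and the inner product $\langle\cdot,\cdot\rangle_B$. We have $\|W_b\|_{(1)}\le\Lambda$ by (3.6). By (3.3) and (3.5),
$$
\sum_b|\langle W_b,O\rangle_B|\le\sum_b\|[E_b,O]\|\le2\Delta\|O\|_{(1)} .
$$
Thus $\langle[H,V],[H,V]\rangle_B\le\Lambda|v|^2$. Combining this with (3.2) and (4.6), we get
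$$
|v|^2\le\Lambda\bigl(\mathcal I_\mu(v)+\mathcal I_\mu(v)^{1/2}|v|\bigr).
$$
This implies $|v|\le2\Lambda\,\mathcal I_\mu(v)^{1/2}$, which is the claim. ∎

## 5. Estimation Error and Oracle Inequalities

From now on, $\rho\in\mathcal S$ is again the unknown state, and $\xi:=\bar Y-e(\rho)$. For $v=\lambda-\mu$, Taylor's formula gives
$$
K(\rho_\mu\|\rho_\lambda)=F(\lambda)-F(\mu)-v\cdot\nabla F(\mu)=\int_0^1(1-s)\,\mathcal I_{\mu+sv}(v)\,ds,\tag{5.1}
$$
and hence
$$
K(\rho_\mu;\rho_\lambda)=\int_0^1\mathcal I_{\mu+sv}(v)\,ds .\tag{5.2}
$$

The next lemma is the usual duality for regularized entropy maximization. For the commutative case, see Dudík, Phillips and Schapire (2007).

**Lemma 4.** *Let $\psi$ be any of the three functions of Section 2, and let $\hat\lambda$ minimize $F(\mu)+\mu\cdot\bar Y+\psi(\mu)$ over $\mathbb R^{\mathcal A}$. Then $\rho_{\hat\lambda}$ is the unique solution of (2.2). Moreover, for all $\lambda\in\mathbb R^{\mathcal A}$, with $v:=\lambda-\hat\lambda$,*
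$$
K(\rho\|\rho_{\hat\lambda})+K(\rho_{\hat\lambda}\|\rho_\lambda)\le K(\rho\|\rho_\lambda)+v\cdot\xi+\psi(\lambda)-\psi(\hat\lambda).\tag{5.3}
$$

**Proof.** The minimizer exists by coercivity or compactness. It satisfies $u:=e(\rho_{\hat\lambda})-\bar Y\in\partial\psi(\hat\lambda)$, or equivalently $\hat\lambda\in\partial\psi^*(u)$. Therefore, for $S\in\mathcal S$,
$$
\psi^*(e(S)-\bar Y)\ge\psi^*(u)+\hat\lambda\cdot\bigl(e(S)-e(\rho_{\hat\lambda})\bigr).
$$
Also ${\rm tr}(S\log S)+\hat\lambda\cdot e(S)=K(S\|\rho_{\hat\lambda})-F(\hat\lambda)$. Thus the objective in (2.2) at $S$ exceeds its value at $\rho_{\hat\lambda}$ by at least $K(S\|\rho_{\hat\lambda})$. This proves the first claim.

A direct computation gives
$$
K(\rho\|\rho_{\hat\lambda})+K(\rho_{\hat\lambda}\|\rho_\lambda)-K(\rho\|\rho_\lambda)=v\cdot\bigl(e(\rho_{\hat\lambda})-e(\rho)\bigr)=v\cdot u+v\cdot\xi .
$$
Since $v\cdot u\le\psi(\lambda)-\psi(\hat\lambda)$, inequality (5.3) follows. ∎

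**Proof of Theorem 1.** We have $\mathbb E|\xi|^2\le9^kp/n$. Changing the data from one copy changes $|\xi|$ by at most $2\cdot3^k\sqrt p/n$. By the bounded differences inequality, with probability at least $1-e^{-t}$,
$$
|\xi|\le3^k(1+\sqrt{2t})\sqrt{p/n}.\tag{5.4}
$$
We work on this event. Let $\kappa\in(0,1]$ be the strong convexity constant that Theorem 4(a) provides on $\Theta(\beta+\sqrt\Delta)$. It satisfies $\kappa\ge e^{-C_1\beta}$ with $C_1=C_1(k,\Delta)$.

(a) The estimator is unconstrained, so we need to localize. By convexity, $\psi(\lambda)-\psi(\hat\lambda)\le\varepsilon|\lambda||v|/2$. Also $|\lambda|\le\beta\sqrt p$. Hence (5.3) gives
$$
K(\hat\rho^\varepsilon;\rho)\le z|v|,\qquad z:=|\xi|+\varepsilon\beta\sqrt p/2 .
$$
If $C$ is large enough, (5.4) ensures that $2z^2/\kappa^2\le\delta_n\le1$. In particular, $z<\kappa$.

Every point of $\mathbb R^{\mathcal A}$ within Euclidean distance $1$ of $\lambda$ belongs to $\Theta(\beta+\sqrt\Delta)$. Keeping only this part of the segment in (5.2), we obtain
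$$
\kappa\,(|v|^2\wedge|v|)\le K(\hat\rho^\varepsilon;\rho)\le z|v| .
$$
Since $z<\kappa$, the case $|v|>1$ is impossible. Therefore $|v|\le z/\kappa$ and $K(\hat\rho^\varepsilon;\rho)\le z^2/\kappa$, which proves (a).

(b) For $\lambda\in\Theta(\beta)\cap\mathbb R^{\mathcal A}$, the whole segment from $\hat\lambda$ to $\lambda$ lies in $\Theta(\beta)$. By (5.1) and (5.3),
$$
K(\rho\|\hat\rho_\psi)-K(\rho\|\rho_\lambda)\le|v||\xi|-\frac{\kappa|v|^2}{2}\le\frac{|\xi|^2}{2\kappa}\le\delta_n .\qquad∎
$$

**Proof of Theorem 2.** We keep the second term on the left of (5.3) in order to obtain the leading constant $1$, as was done for trace regression by Koltchinskii, Lounici and Tsybakov (2011).

By Hoeffding's inequality and the union bound, $\max_a|\xi_a|\le\varepsilon$ with probability at least $1-e^{-t}$. On this event, $v\cdot\xi\le\varepsilon\|v\|_w/2$ for all $v$.

Let $\lambda\in\Theta(\beta)$ and $J:=\{a:|\lambda_a|>\varepsilon\}$. The triangle inequality gives
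$$
\|\lambda\|_w-\|\hat\lambda\|_w\le\|v_J\|_w-\|v_{J^c}\|_w+2\|\lambda_{J^c}\|_w .
$$
Consequently,
$$
v\cdot\xi+\psi(\lambda)-\psi(\hat\lambda)\le2\varepsilon\bigl(\|v_J\|_w-\tfrac14\|v\|_w\bigr)+2\varepsilon\|\lambda_{J^c}\|_w .
$$

Let $\theta^2$ be the minimum of $\mathcal I_\mu(v)$ over the segment from $\hat\lambda$ to $\lambda$, which lies in $\Theta(\beta)$. By (5.1), $K(\rho_{\hat\lambda}\|\rho_\lambda)\ge\theta^2/2$. Apply Theorem 4(b) at a point where the minimum is attained, and denote its constant by $A=(2\beta)^{C\beta}$. Then (5.3) yields
$$
K(\rho\|\hat\rho_\psi)-K(\rho\|\rho_\lambda)\le2\varepsilon A|J|^{1/2}\theta-\frac{\theta^2}2+2\varepsilon\|\lambda_{J^c}\|_w\le2A^2\varepsilon^2|J|+2\gamma^k\varepsilon\sum_{a\notin J}|\lambda_a| .
$$
By the choice of $J$, this is (2.3) with a larger $C$. ∎

## 6. Minimax Lower Bounds

We use two standard facts (see Tsybakov (2009), Chapter 2).

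First, suppose $M\ge2$ states are at pairwise distance at least $2d$ in some metric, and the laws of the data have pairwise Kullback-Leibler divergence at most $(\log M)/100$. Then, for every estimator, one of the states is estimated with error at least $d$ with probability at least $1/3$. This follows from Fano's inequality for $M\ge3$ and from Pinsker's inequality for $M=2$. For an arbitrary measurement of $n$ copies, monotonicity of relative entropy bounds the divergence of the data by $nK(S_1\|S_2)$.

Second, $\{\pm1\}^h$ contains a set $\mathcal U_h$ of at least $2\vee e^{h/8}$ points at pairwise Hamming distance at least $h/4$.

**Lemma 5.** *Let $P_+$ and $P_-$ be the laws of $h\ge1$ independent signs with means $\delta$ and $-\delta$, where $0\le\delta\sqrt h\le1/2$. Then $\|P_+-P_-\|_1\ge\delta\sqrt h/4$.*

**Proof.** Let $T$ be the sum of the signs and let $u=h^{-1/2}$. Then
$$
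\mathbb E_\pm\sin(uT)=\pm{\rm Im}\,(\cos u+i\delta\sin u)^h .
$$
The modulus of this power is at least $\cos^hu\ge1/2$. Its argument $h\arctan(\delta\tan u)$ lies in $[\delta\sqrt h/2,\,1]$. Hence its imaginary part is at least $\delta\sqrt h/8$. ∎

**Proof of Theorem 3.** Below, $c_1>0$ is a sufficiently small numerical constant.

(a) Choose greedily $h\ge p/(k\Delta)$ words $a_1,\dots,a_h\in\mathcal A$ with disjoint supports. Let $\delta^2:=c_1/(n\vee h)$ and
$$
S_u:=m^{-1}\prod_{j\le h}(I+\delta u_jE_{a_j}),\qquad u\in\mathcal U_h .
$$
These are commuting Gibbs states with coefficients $\pm{\rm artanh}\,\delta$, so they belong to the class. In the state $S_u$, the observables $E_{a_j}$ are independent signs with means $\delta u_j$. Thus $K(S_u\|S_{u'})\le4h\delta^2$. By Lemma 5, $\|S_u-S_{u'}\|_1\ge\delta\sqrt h/8$ for $u\ne u'$. Since $4nh\delta^2\le h/800$, the claim follows.

(b) Let $R=\lfloor N/2\rfloor$, and let $Z_i$ be $\sigma_3$ acting on qubit $i$. For an injection $\pi$ from $\{1,\dots,s\}$ into the last $R$ qubits, define
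$$
S_\pi:=m^{-1}\prod_{j\le s}(I+\delta Z_jZ_{\pi(j)}),\qquad\delta^2:=c_1\Bigl(\frac{\log N}n\wedge\frac1s\Bigr).
$$
A uniformly random injection agrees with a given one in more than $s/2$ places with probability at most $2^s(R/2)^{-s/2}$. Hence there are $M\ge(R/8)^{s/2}$ injections that differ pairwise in at least $s/2$ places.

The spins $z$ of the last $R$ qubits are uniform in every state $S_\pi$. Given $z$, the first $s$ spins are independent with means $\delta z_{\pi(j)}$. Thus $K(S_\pi\|S_{\pi'})\le4s\delta^2$.

For two of the selected injections, the number $h(z)$ of indices $j$ with $z_{\pi(j)}\ne z_{\pi'(j)}$ has mean at least $s/4$. By Lemma 5,
$$
\|S_\pi-S_{\pi'}\|_1\ge\frac\delta4\,\mathbb E\sqrt{h(z)}\ge\frac{\delta\,\mathbb Eh(z)}{4\sqrt s}\ge\frac{\delta\sqrt s}{16}.
$$
Since $4ns\delta^2\le(\log M)/100$, the claim follows.

(c) Let
$$
T:=\frac{\sigma_1+\sigma_2+\sigma_3}{\sqrt3},\qquad b:=\frac\beta{\sqrt3},\qquad r:=\tanh b,\qquad\delta^2:=\frac{c_1}n .
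$$
Put $g:=1-r\in[e^{-2b},2e^{-2b}]$. The assumption $n\ge Ne^{3\beta}$ implies $\delta\le g<r$ and $N\delta^2/g\le1$. Consider the states $\bigotimes_{i\le N}(I_2+r_iT)/2$, where $r_i\in\{r,r-\delta\}$ is chosen according to $u\in\mathcal U_N$. They belong to the class.

In each Pauli basis, the outcome on qubit $i$ has mean $r_i/\sqrt3$. Bounding relative entropy by the $\chi^2$-divergence, we see that the laws of the data have pairwise divergence at most $nN\delta^2\le N/800$.

For one qubit, comparing the smaller eigenvalues gives
$$
d_H^2\ge\tfrac12\bigl(\sqrt{g+\delta}-\sqrt g\bigr)^2\ge\frac{\delta^2}{12g}.
$$
The fidelity $1-d_H^2/2$ is multiplicative over tensor products. Hence two distinct states of the family satisfy
$$
d_H^2\ge2\bigl(1-e^{-N\delta^2/(96g)}\bigr)\ge\frac{N\delta^2}{96g}\ge\frac{c_1e^\beta N}{192\,n},
$$
which completes the proof. ∎
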